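# The space complexity of streaming pattern matching is Θ(log² n / log log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Porat and Porat (2009) showed that the occurrences of a length-$m$ pattern in a length-$n$ stream can be reported with high probability using $O(\log n\log m)$ bits. The best known lower bound was $\Omega(\log n)$. We improve both bounds and show that the complexity is $\Theta(\log n\log m/\log\log n)$ bits whenever $2^{(\log n)^{\Omega(1)}}\le m\le n/2$. The lower-bound method also determines the space complexity of streaming $k$-mismatch, for polylogarithmic $k$, up to a factor $O(\log\log m)$.

## 1. Introduction

**The problem.** A pattern $P$ of length $m\le n$ over $\{1,\dots,\sigma\}$, where $2\le\sigma\le n^{O(1)}$, is preprocessed and then discarded. A text $T$ of length at most $n$, fixed independently of the algorithm's coins, then arrives one symbol at a time. After each symbol the algorithm must say whether an occurrence of $P$ ends there.

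Space is the worst-case number of bits used while reading the text. It includes everything retained about $P$, all hash seeds, and all workspace. Logarithms are binary, and $T(i,j]$ denotes $T[i+1..j]$.

**Previous results.** Porat and Porat [PP] gave an algorithm using $O(\log n\log m)$ bits. Ergün, Jowhari and Sağlam [EJS] removed the offline preprocessing, and Breslauer and Galil [BG] achieved constant time per symbol. To my knowledge, the space bound has not been improved, and the best lower bound is the $\Omega(\log n)$ that follows from testing equality (for $m\ge\log n$). The gap is noted in [CJPS, §10].

In the *$k$-mismatch problem*, the algorithm reports each alignment at Hamming distance at most $k$, together with its mismatches. For $n=m^{O(1)}$, Clifford, Kociumaka and Porat [CKP] gave an upper bound of $O(k\log m\log\frac mk)$ bits and a lower bound of $\Omega(k(\log\frac mk+\log\sigma))$. They conjectured that the lower bound can be raised by a factor $\log\frac mk$ [CKP, Conjecture 6.1]. Their evidence is the cost of encoding all alignments between prefixes of the pattern and suffixes of the text, which is $\Omega(\log^2m)$ bits even for exact matching.

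**New results.**

**Theorem 1.** Let $\log^{17}n\le m\le n/2$. A streaming pattern matching algorithm for binary strings, each of whose answers is wrong with probability at most $1/n$, uses $\Omega(\log n\log m/\log\log n)$ bits.

**Theorem 2.** Let $16\le m\le n$. There is a streaming pattern matching algorithm that uses $O(\log n\log m/\log\log m)$ bits and, with probability at least $1-1/n$, gives only correct answers.

The bounds match when $2^{(\log n)^\varepsilon}\le m\le n/2$ for any fixed $\varepsilon>0$. In particular, for $n^{\Omega(1)}\le m\le n/2$ the complexity is
$$\Theta(\log^2 n/\log\log n)\text{ bits}.$$
So an optimal algorithm uses less space than it takes to list the current prefix–suffix alignments.

**Theorem 3.** Let $1\le k\le m^{1/20}$. A streaming $k$-mismatch algorithm for binary texts of length $2m$, each of whose answers is wrong with probability at most $1/8$, uses $\Omega(k\log^2m/\log(k\log m))$ bits.

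For $k\le(\log m)^{O(1)}$, this proves the conjecture of [CKP] up to a factor $O(\log\log m)$. Both lower bounds hold even with unlimited computation, a free clock, and free access to a random string.

**Approach.** A similar use of length scales appears in the work of Gawrychowski, Merkurev, Shur and Uznański [GMSU] on longest palindromes in streams. They keep $O(1)$ fingerprint checkpoints per length scale. Raising the ratio between scales from $2$ to $B$ reduces their space to $O(\log n/\log B)$ words, at the price of an $O(B)$-factor approximation. Their lower bound plants independent information at every scale.

Our algorithm for exact matching keeps one checkpoint per scale, with a super-constant ratio between scales. Here the price is that comparisons with the pattern become unreliable, and we show how to find the resulting errors afterwards. Our lower bound shows that with a large enough polylogarithmic ratio, every scale needs its own $\Omega(\log n)$ bits.

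## 2. The lower bounds

The hard text repeatedly presents a prefix of the pattern with one letter replaced. The algorithm does not know the correct letter, so it must remember the presented one until that prefix ends. It cannot remember all these letters, so it must later forget most of them. The information that is later forgotten takes space in addition to the information that survives. Nesting the construction adds up these costs over all scales.

### 2.1 The instance

A deterministic $S$-bit algorithm consists of a map from patterns to states in $\{0,1\}^S$, and time-dependent transition and output functions. A randomized algorithm is a random choice $\rho$ among these finitely many algorithms. Throughout this section, $m$ and $n$ are sufficiently large.

We build strings from *letters*, which are binary strings of a common length at most $\sqrt m$. We use a set $\Gamma$ of $2^\lambda$ letters, where $\lambda\ge8$.

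- **For Theorem 1:** put $S_0=\lceil\log n\rceil^2$, $\lambda=\lfloor\log n\rfloor-4$ and $\Gamma=\{0,1\}^\lambda$. The letters $x_{j,a}$ below are uniform in $\Gamma$.
- **For Theorem 3:** put $S_0=k\lceil\log m\rceil^2$, $c=\lfloor\frac14\log m\rfloor$ and $\lambda=kc$. A letter of $\Gamma$ consists of $k$ blocks of length $2^c$, each containing exactly one 1. The letters $x_{j,a}$ are all-zero.

We may assume $S\le S_0$, since otherwise the theorem holds. Put
$$B=2^9S_0,\qquad D=\left\lfloor\frac{\log m}{8\log B}\right\rfloor .$$
The hypotheses of either theorem give $D\ge1$.

For $j\in[D]$ and $a,r\in[B]$, choose $x_{j,a}$ as above and $y_{j,a,r}$ uniformly from $\Gamma$. All these choices are independent of each other and of $\rho$. Let $V_j$ be the collection of letters with first index $j$, and let $V=(V_1,\dots,V_D)$.

Starting from empty strings $P_0$ and $Q_0$, define
$$F_{j,a}(y)=P_{j-1}\,(x_{j,1}Q_{j-1})\cdots(x_{j,a-1}Q_{j-1})\;y\,Q_{j-1},$$
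$$P_j=F_{j,B}(x_{j,B}),\qquad Q_j=\prod_{a=1}^B\prod_{r=1}^BF_{j,a}(y_{j,a,r}).$$
Products denote concatenation. We call $F_{j,a}(y_{j,a,r})$ *trial $r$ of row $a$*.

The strings $P_j$ and $Q_j$ depend only on $V_{\le j}$, and all lengths are deterministic. Counting letters, we have $|P_j|\le|Q_j|$ and
$$|Q_j|+1\le B^2(B+1)(|Q_{j-1}|+1).$$
So $P_D$ and $Q_D$ have fewer than $B^{4D}\le\sqrt m$ letters, and hence fewer than $m$ bits.

The pattern $P$ is $P_D$ followed by zeros up to length $m$. Every $F_{j,a}(x_{j,a})$ is a proper prefix of $P$. We run the algorithm with pattern $P$ on the text $Q_D$. A *copy* of $Q_j$ means one of the occurrences given by the recursive definition, so its position is deterministic.

### 2.2 Each scale adds entropy

**Lemma 4.** Fix a copy of $Q_j$ with $j\ge1$, and let $s$ be the state at its end. It contains a copy of $Q_{j-1}$ whose end state $s'$ satisfies
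$$H(s'\mid\rho,V_{<j})\ \ge\ H(s\mid\rho,V_{\le j})+\lambda/2 .$$

Apply the lemma $D$ times, starting with the whole text. This gives a state of entropy at least $D\lambda/2$. Hence $S\ge D\lambda/2$, which proves Theorems 1 and 3.

*Proof of Lemma 4.* Let $u$ be the state at the start of the copy. Write $Z=(\rho,V_{<j})$ and $R_a=(x_{j,a},y_{j,a,1},\dots,y_{j,a,B})$.

**Step 1: find a row about which the algorithm knows little.** This is the usual round-elimination step [MNSW]. By the chain rule,
$$\sum_aI(u;R_a\mid Z,R_{<a})\le S.$$
Fix $a$ whose term is at most $S/B\le2^{-9}$. Put $G=(Z,R_{<a})$ and $K=(G,u)$. Since $R_a$ is independent of $G$, we have $I(K;R_a)\le2^{-9}$. By Pinsker's inequality,
$$(K,R_a)\text{ is within total variation distance }1/32\text{ of the product of its marginals.}\tag{1}$$

Abbreviate $x=x_{j,a}$, $y_r=y_{j,a,r}$ and $y=(y_1,\dots,y_B)$. Let $s_r$ be the state after trial $r$ of row $a$. The earlier rows and the map $F_{j,a}(\cdot)$ are determined by $G$. Therefore:

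- $s_r$ is a function of $(K,y)$;
- $s_B$ is a function of $(s_r,G,y_{>r})$.

**Step 2: find a letter that is forgotten by the end of the row.** We have
$$\sum_rH(y_r\mid s_B,K,y_{>r})=H(y\mid s_B,K)\ge B\lambda-2^{-9}-S\ge B(\lambda-1).$$
Fix $r$ with
$$H(y_r\mid s_B,K,y_{>r})\ge\lambda-1.\tag{2}$$

**Step 3: this letter is remembered at the end of its trial.** We claim that
$$H(y_r\mid s_r,K)\le1+\lambda/4.\tag{3}$$

Write $s_r=f(K,y)$. Let $y'$ be uniform in $\Gamma^B$ and independent of $(\rho,V)$. We will recover $y'_r$ from $(K,f(K,y'))$ with error probability at most $3/16$. By (1), the same decoder recovers $y_r$ from $(K,s_r)$ with error probability at most $3/16+1/32<1/4$. Fano's inequality then gives (3).

For a value $v$ of $V$, consider the following *test input*. The pattern is $P(v)$, and the text is the concatenation of:

1. $Q_D(v)$ up to the start of row $a$ in our copy;
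2. the strings $F_{j,a}(y'_1),\dots,F_{j,a}(y'_r)$;
3. the part of $P(v)$ that follows its prefix $F_{j,a}(x)$.

This text has length at most $2m$. Its last $m$ bits are $P(v)$ with one letter $x$ replaced by $y'_r$.

Fix a value $\kappa$ of $K$, which also fixes $\rho$. Call $v$ *compatible* if $\Pr[V=v\mid K=\kappa]>0$. For compatible $v$, the state after part 2 is $f(\kappa,y')$. So a decoder that knows $\kappa$ and this state can compute the final answer on the test input for any compatible $v$.

Let $\mathrm{err}(\kappa,v)$ be the probability over $y'$ that this answer is wrong. Since $(V,y')$ is independent of $\rho$, the expectation of $\mathrm{err}(K,V)$ is at most the algorithm's error probability.

*Decoder for Theorem 3.* Use a compatible $v$ that minimizes $\mathrm{err}(\kappa,v)$. The last alignment has exactly $k$ mismatches, and their positions reveal $y'_r$. The error probability is at most $1/8$.

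*Decoder for Theorem 1.* Call $z\in\Gamma$ *likely* if $\Pr[x=z\mid K=\kappa]\ge2^{-\lambda-1}$. For each likely $z$, let $v_{\kappa,z}$ minimize $\mathrm{err}(\kappa,v)$ among compatible $v$ with $x=z$. Then
$$\mathbb E_K\sum_{z\text{ likely}}\mathrm{err}(K,v_{K,z})\ \le\ 2^{\lambda+1}\,\mathbb E\,\mathrm{err}(K,V)\ \le\ 2^{\lambda+1}/n\ \le\ 1/8 .$$

The decoder outputs a likely $z$ whose test input $v_{\kappa,z}$ reports a match, if there is one. It is correct whenever $y'_r$ is likely and none of these tests errs.

Each unlikely letter contributes more than $2^{-\lambda-1}$ to the total variation distance between the uniform distribution and the law of $x$ given $K=\kappa$. By (1), $y'_r$ is therefore unlikely with probability at most $1/16$. The total error is at most $3/16$, which proves (3).

**Step 4: add the two kinds of information.** Since $s_B$ is a function of $(s_r,G,y_{>r})$,
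$$H(s_r\mid Z)\ \ge\ H(s_r\mid G,y_{>r})\ =\ H(s_B\mid G,y_{>r})+H(s_r\mid s_B,G,y_{>r}).$$

The first term is at least $H(s_B\mid\rho,V_{\le j})$. This is at least $H(s\mid\rho,V_{\le j})$, because $s$ is a function of $(s_B,\rho,V_{\le j})$.

By (2) and (3), the second term is at least
$$I(s_r;y_r\mid s_B,K,y_{>r})\ \ge\ H(y_r\mid s_B,K,y_{>r})-H(y_r\mid s_r,K)\ \ge\ \tfrac34\lambda-2\ \ge\ \lambda/2 .$$

Trial $r$ ends with a copy of $Q_{j-1}$, so we may take $s'=s_r$. ∎

## 3. The algorithm

Notation in this section is independent of Section 2. Put $w=\lceil\log n\rceil$. A *word* is $O(w)$ bits.

We use Karp–Rabin fingerprints [KR]. Take a prime $p$ with $\sigma n^{10}<p\le2\sigma n^{10}$, choose $\xi\in\mathbb F_p$ uniformly, and put $\varphi(X)=\sum_iX[i]\,\xi^{|X|-i}$. A fingerprint takes one word and can be updated when a symbol is appended.

Distinct strings define distinct polynomials in $\xi$. So, except with probability at most $n^{-4}$, distinct substrings of $P$ and $T$ have distinct fingerprints. In correctness arguments we fix a $\xi$ with this property.

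### 3.1 One checkpoint per scale

A *rung* is a pair $(U,W)$ in which $U$ is a nonempty proper prefix of $W$. Cut $W$ at the end of every occurrence of $U$:
$$W=U\,X_1\cdots X_r\,X_*.$$
Here $U$ occurs $r+1$ times in $W$. We call $X_1,\dots,X_r$ the *pieces* and the possibly empty string $X_*$ the *tail*. The rung is *uniform* if all its pieces are equal.

**The rung procedure.** Its input is the text with some positions *marked*. A *phrase* is the text between two consecutive marks, and the *open phrase* is the text since the last mark. The procedure has an equality test for each piece and for the tail. A uniform rung uses a single test for all its pieces, and an empty tail is tested by length alone.

The procedure outputs a mark at time $\tau$ if the last $r+1$ input marks $\mu_0<\dots<\mu_r\le\tau$ exist and:

- $T(\mu_{i-1},\mu_i]$ passes the test for $X_i$, for every $i\in[r]$;
- $T(\mu_r,\tau]$ passes the test for $X_*$.

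Suppose the tests are exact and the input marks are precisely the ends of occurrences of $U$. Then the output marks are precisely the ends of occurrences of $W$. Indeed, the conditions spell out $W$. Conversely, the occurrences of $U$ inside an occurrence of $W$ are exactly those used to cut $W$.

To implement the procedure, keep the length and fingerprint of the open phrase. This is the rung's single checkpoint. Apply all piece tests whenever a phrase closes, and apply the tail test to the open phrase at every step. Keep $r$ bits, the $i$th of which says whether the last $i$ phrases passed the tests for $X_1,\dots,X_i$ (the shift-and method [BYG]). For a uniform rung, keep a counter of consecutive passing phrases instead.

A *full test* compares lengths and fingerprints, and is exact. With full tests a rung takes $O(r+1)$ words, and a uniform rung takes $O(1)$ words.

Call a string *aperiodic* if its least period exceeds half its length. We use the Fine–Wilf theorem [FW]: a string of length at least $q+q'$ with periods $q$ and $q'$ has period $\gcd(q,q')$.

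**Lemma 5 (ladder).** For every integer $B\ge2$, there are prefixes $U_0,\dots,U_\ell=P$ of increasing lengths such that:

- $|U_0|=1$ and $\ell=O(1+\log|P|/\log B)$;
- $U_j$ is aperiodic for $j<\ell$;
- each rung $(U_j,U_{j+1})$ is uniform or has fewer than $2B$ pieces.

*Proof.* Occurrences of an aperiodic string $U$ are more than $|U|/2$ apart. So a rung $(U,W)$ with $U$ aperiodic and $|W|\le B|U|$ has fewer than $2B$ pieces.

Let $U\ne P$ be the current aperiodic prefix. In at most two rungs we will reach either $P$ or an aperiodic prefix of length at least $B|U|$. If $|P|\le B|U|$, go to $P$. Otherwise let $Y=P[1..B|U|]$, and go to $Y$ if it is aperiodic.

It remains to treat the case in which $Y$ has least period $q\le|Y|/2$. Then $P[1..q]$ is primitive, that is, not a power of a shorter string. Also $|U|\le2q-1$, because $U$ is aperiodic. The prefix $U'=P[1..2q-1]$ is aperiodic, since by Fine–Wilf a period less than $q$ would contradict primitivity. Go to $U'$ unless $U'=U$.

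Next go to the shortest prefix $W$ that lacks period $q$, or to $W=P$ if there is none. We have $|W|\ge B|U|$.

The rung $(U',W)$ is uniform. No occurrence of $U'$ ends at the symbol that breaks the period. For $q=1$ this is clear, and for $q\ge2$ the last symbol of $U'$ equals the one $q$ places earlier. Within the periodic part, primitivity implies that $U'$ occurs exactly at the offsets $0,q,2q,\dots$ at which it fits. So all pieces are equal.

Finally, if $W$ lacks period $q$, then it is aperiodic. Suppose it has a period $q'\le|W|/2$. Since $|W|\ge2q+1$, we have $q+q'\le|W|-1$. Apply Fine–Wilf to $W$ without its last symbol. By primitivity, $q$ divides $q'$. Hence
$$W[|W|]=W[|W|-q']=W[|W|-q],$$
which contradicts the choice of $W$. ∎

### 3.2 Reduction to short patterns

**Proposition 6.** Let $C\ge2$ be an integer with $C^2\le\log n$. A pattern of length at most $M=2^C$, over an alphabet of size $n^{O(1)}$, can be matched in a text of length at most $n$ using $O(C/\log C)$ words, with total error probability at most $n^{-3}$.

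*Proof of Theorem 2 from Proposition 6.* Put $C=\lfloor\sqrt{\log m}\rfloor$ and apply Lemma 5 with $B=2^{C-1}$. This gives $O(\log m/C)$ rungs. Mark the occurrences of $U_0$ by direct comparison, and feed each rung's output marks to the next rung.

Use full tests for uniform rungs and for all tails. A nonuniform rung has $r<2^C$ pieces, and must decide whether its last $r$ phrases are $X_1,\dots,X_r$. This amounts to matching the pattern $\varphi(X_1)\cdots\varphi(X_r)$ in the stream of phrase fingerprints, over an alphabet of size $p=n^{O(1)}$. Use Proposition 6 for this, with fresh randomness.

The total number of words is
$$O\!\left(\frac{\log m}{C}\cdot\frac{C}{\log C}\right)=O\!\left(\frac{\log m}{\log\log m}\right).$$

For each instance of Proposition 6, consider the stream it would receive if its input marks were correct. This stream is independent of the instance's coins. If no instance errs on its stream, then all marks are correct, by induction along the ladder. The failure probability is at most $n^{-4}+n\cdot n^{-3}\le1/n$. ∎

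The rest of this section proves Proposition 6. From now on, $P$, $T$, $p$ and $\varphi$ refer to that instance. We may assume that $C$ exceeds a sufficiently large constant, since otherwise we can store the pattern and the current window.

### 3.3 Reduction to a prefix of the form $UVU$

Apply Lemma 5 with $B=\lceil\sqrt C\rceil$, obtaining $O(C/\log C)$ rungs. A rung with at most one piece takes $O(1)$ words with full tests. If all rungs are of this kind, we are done.

Otherwise let $(U,W)=(U_h,U_{h+1})$ be the last rung with at least two pieces. Let $P'$ be the prefix of $W$ that ends with the third occurrence of $U$. Since $U$ is aperiodic, its first and third occurrences are disjoint. Thus
$$P'=UVU$$
for some string $V$, and $P'$ contains exactly three occurrences of $U$.

It suffices to find the occurrences of $P'$. To see this, suppose $P'\ne W$. The rung $(P',W)$ has no more pieces than $(U,W)$. If $(U,W)$ is uniform, then $P'$ starts at exactly the occurrences of $U$ other than the last two, so $(P',W)$ is uniform too. With full tests, this rung therefore takes $O(B)$ words. Every later rung takes $O(1)$ words.

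We will find the first $U$ in $UVU$ using short, unreliable tests. The final $U$ will then supply the full fingerprints needed to check those tests.

### 3.4 Matching $U$ with short tests

Call each test for a nonempty string in the first $h$ rungs a *type*. There are at most $N=O(C^{3/2})$ types, where we take $N\ge1$. For a type $e$, let $X_e$ be the string it tests for, and put $x_e=\varphi(X_e)$. We cannot afford to store all the $x_e$. Put
$$b=\lceil w/C^{3/4}\rceil\ge C^{5/4},\qquad t=\lceil12w/b\rceil=O(C^{3/4}).$$

To hash a fingerprint to $b$ bits, split its bits into coefficients in $\mathbb F_{2^b}$ and evaluate the resulting polynomial at a *seed* in $\mathbb F_{2^b}$. Under a uniform seed, two distinct fingerprints collide with probability at most $\eta=O(C^{3/4})\,2^{-b}$. Since $C$ is large,
$$4NM\eta\le2^{-b/2},\qquad\text{and so}\qquad(4NM\eta)^t\le n^{-6}.\tag{4}$$

A seed is *faithful* for $e$ if it separates $x_e$ from every other fingerprint of a length-$|X_e|$ substring of $P$. A uniform seed is faithful with probability at least $1-M\eta\ge1/2$. During preprocessing, choose a uniformly random faithful seed for each type, independently.

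The *short test* for $e$ accepts a string if its length is $|X_e|$ and its fingerprint has the same hash as $x_e$. It takes $O(b)$ bits to store.

Run the first $h$ rungs with short tests. The *$0$-marks* are the occurrences of $U_0$, and the *$j$-marks* are the outputs of the rung $(U_{j-1},U_j)$.

Whenever test $e$ accepts at time $\tau$, emit a *token* $(e,\tau,y)$, where $y$ is the full fingerprint of the tested string. The token is *false* if $y\ne x_e$. It *lies in* an interval if that interval contains $(\tau-|X_e|,\tau]$. Each type emits at most one token per step. By faithfulness,
$$\text{no false token lies in an interval whose text is a substring of }P.\tag{5}$$

**Lemma 7.** Let $0\le j\le h$ and $I=(\tau-|U_j|,\tau]$.

(a) If $\tau$ is a $j$-mark, then $\tau\ge|U_j|$. If also no false token lies in $I$, then $U_j$ ends at $\tau$.

(b) If $U_j$ ends at $\tau$, then $\tau$ is a $j$-mark, and every type of the first $j$ rungs has a token lying in $I$.

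(c) If the text on $I$ is a substring of $P$, then $\tau$ is a $j$-mark if and only if $U_j$ ends at $\tau$.

*Proof.* Use induction on $j$. The case $j=0$ is immediate. For every $j$, part (c) follows from (a), (b) and (5).

For (a), short tests check lengths exactly. So the first input mark used is $\mu_0=\tau-|U_j|+|U_{j-1}|$. By induction $\mu_0\ge|U_{j-1}|$, and hence $\tau\ge|U_j|$. If no false token lies in $I$, then $U_{j-1}$ ends at $\mu_0$ by induction. The phrases that follow, and the open phrase, then equal the pieces and the tail.

For (b), apply (c) for $j-1$. The $(j-1)$-marks in $[\tau-|U_j|+|U_{j-1}|,\tau]$ are exactly the ends of occurrences of $U_{j-1}$. So the procedure sees the true pieces and tail. Each test accepts its string and emits a token lying in $I$, and $\tau$ is marked. Tokens of the earlier types come from (b) applied to the prefix $U_{j-1}$ of this occurrence. ∎

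### 3.5 Finding the last false token of each type

Tokens are too numerous to store, and many of them may be false. However, with very high probability only a few *types* have false tokens in a short interval. Similar reasoning is used in protocols for multiple equality testing [HPZ]. We exploit it with a sketch in which each value is added on arrival and cancelled by its successor, in the spirit of offline memory checking [BEGKN].

For every interval $J=(iM,(i+2)M]$ with $i\ge0$, a data structure called a *ledger* processes the tokens emitted during $J$. At most two ledgers are active at any time.

**Lemma 8.** A ledger can be maintained in $O(C^{3/4})$ words so that the following holds with probability at least $1-2n^{-6}$. Suppose the ledger is copied at any time, and the copy is then given the values $x_e$, one at a time and in any order. Within the same space, the copy can determine for each type the time of the last false token it has processed, or that there was none.

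*Proof.* **The sketch.** Consider a vector $z$ over $\mathbb F_p$, initially zero, indexed by pairs $(e,\tau)$ with $\tau\in J$. Number these at most $2NM<p$ indices by distinct nonzero field elements $\alpha_i$. We store only the $4t$ sums
$$\sum_iz_i\alpha_i^{\,d},\qquad0\le d<4t.$$
These can be updated when we add to a coordinate.

If $z$ has at most $2t$ nonzero coordinates, the minimal linear recurrence of these sums has characteristic polynomial $\prod_{z_i\ne0}(X-\alpha_i)$. The Berlekamp–Massey algorithm [Mas] computes it with $O(t)$ field elements of workspace. Evaluating it at each $\alpha_i$ gives the support of $z$. This is standard Reed–Solomon syndrome decoding.

**Processing a token.** For each type, store the time of its latest token relative to $J$, and a flag saying whether the type is *watched*. Initially no type is watched. Process a token $(e,\tau,y)$ as follows.

1. If $e$ has a previous token in $J$, at time $\tau'$, do one of the following.
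   - If $e$ is watched and $y$ differs from its stored value, set $c_e=\tau'$.
   - If $e$ is unwatched, subtract $y$ from $z[e,\tau']$ and hash $y$ with the seed drawn for the previous token. If the result differs from the stored hash, make $e$ watched and set $c_e=\tau'$.
2. If $e$ is now watched, store $y$ as its value. Otherwise add $y$ to $z[e,\tau]$, draw a **fresh** uniform seed, and store that seed and the hash of $y$ in place of the old ones.

Give up if more than $t$ types would become watched. The space is $O(tw+Nb)=O(C^{3/4}w)$ bits.

**Receiving $x_e$.** If $e$ has had no token, do nothing. Otherwise let $\tau'$ be the time of its last token. If $e$ is unwatched, subtract $x_e$ from $z[e,\tau']$. If $e$ is watched and its stored value differs from $x_e$, set $c_e=\tau'$.

**What the copy then holds.** Let the tokens of type $e$ have times $\tau_1<\dots<\tau_s$ and values $y_1,\dots,y_s$. Put $y_{s+1}=x_e$, and call $\tau_i$ a *change* if $y_i\ne y_{i+1}$. The last false token is exactly the last change, and there is no false token if there is no change.

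For a watched type, the last change is $c_e$. Moreover, for every type,
$$z[e,\tau_i]=\begin{cases}y_i-y_{i+1}&\text{if $e$ was unwatched after token $i$,}\\0&\text{otherwise,}\end{cases}$$
and all other coordinates are zero. So the support of $z$ gives all changes of the unwatched types. It remains to bound the size of this support and the number of watched types.

**Few types are bad.** Call $e$ *bad* if its short test accepts some string $T(\tau-|X_e|,\tau]\ne X_e$ with $\tau\in J$, whether or not the algorithm ever tests that string. This event depends only on the preprocessing seed of $e$, so these events are independent.

Conditioning on faithfulness at most doubles a probability. Each type is therefore bad with probability at most $2\cdot2M\eta$. By (4), the probability that at least $t$ types are bad is at most $n^{-6}$. Only bad types have changes or become watched.

**Few changes are missed.** Fix the preprocessing seeds. This fixes the token stream, which has at most $2NM$ tokens in $J$. Call a change *missed* if the hash comparison in step 1 is performed for it and the hashes agree.

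Each comparison uses its own fresh seed, so any $t$ given changes are all missed with probability at most $\eta^t$. The probability of at least $t$ missed changes is thus at most $(2NM\eta)^t\le n^{-6}$.

Suppose neither of these two events occurs. Then the ledger never gives up. In any copy, a nonzero coordinate of $z$ is one of the following:

- a missed change;
- the change that made its type watched;
- the last token of an unwatched type.

The last two kinds together contribute at most one coordinate per bad type. So $z$ has fewer than $2t$ nonzero coordinates, and its support is recovered. ∎

### 3.6 Matching $UVU$ exactly

At each $h$-mark $\tau$, after the ledgers have processed the tokens of time $\tau$, start a *job*. The job copies an active ledger whose interval contains $I=(\tau-|U|,\tau]$. Such a ledger exists because $|U|\le M$.

During the next $|VU|$ steps, the job computes the fingerprint of the arriving text. For each type $e$, it also takes the first token of type $e$ lying in
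$$I'=(\tau+|V|,\ \tau+|VU|]$$
and gives that token's value to its ledger copy as $x_e$.

At time $\tau+|VU|$, the job ends. It reports an occurrence of $P'$ if:

1. the fingerprint equals $\varphi(VU)$;
2. a value was supplied for every type; and
3. according to the ledger copy, no type's last false token lies in $I$.

If starting a job would create four active jobs, discard the oldest.

Assume that all ledgers satisfy the conclusion of Lemma 8. If condition 1 holds, then the text on $I'$ is $U$. By Lemma 7(b) and (5), condition 2 then holds and every supplied value is the true $x_e$. All tokens of one type cover intervals of the same length. So condition 3 then says exactly that no false token lies in $I$.

**Every report is correct.** Condition 1 shows that $VU$ follows position $\tau$. Condition 3 and Lemma 7(a) show that $U$ ends at $\tau$.

**Every occurrence is reported.** Consider an occurrence of $P'$ whose first $U$ ends at $\tau$. By Lemma 7(c), the $h$-marks in $[\tau,\tau+|VU|]$ are exactly the ends of its three occurrences of $U$. So a job starts at $\tau$, and only two more start during its lifetime. It is therefore not discarded. Condition 1 holds, hence so does condition 2, and condition 3 holds by (5).

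**Error probability.** There are at most $n$ ledgers. Including fingerprint collisions, the failure probability is at most $n^{-4}+2n^{-5}\le n^{-3}$.

**Space.**

| Component | Words |
|---|---|
| Checkpoints, counters and shift-and bits of all rungs | $O(C/\log C)$ |
| Full tests for the rungs from $P'$ to $P$ | $O(\sqrt C+C/\log C)$ |
| Short tests, $O(Nb)$ bits in total | $O(C^{3/4})$ |
| Two ledgers and three jobs | $O(C^{3/4})$ |

The total is $O(C/\log C)$ words. This proves Proposition 6, and with it Theorem 2. ∎

## 4. Scope

The algorithm of Theorem 2 preprocesses the pattern offline in expected polynomial time, as the model of [PP] allows. It spends $2^{O(\sqrt{\log m})}(\log n)^{O(1)}$ time per text symbol. I do not know whether the same space is achievable with one-pass preprocessing, as in [EJS], or with constant time per symbol, as in [BG]. Theorem 1 applies to both of those settings, so those algorithms use optimal space up to a factor $O(\log\log n)$. Theorems 1 and 2 also leave a gap for very short patterns, with $\log\log m=o(\log\log n)$.
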